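\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[textwidth=15cm, textheight=21cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Propagation of smallness]{Propagation of Smallness for Gradients and Moran Constructions}
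\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Logunov and Malinnikova conjectured that the gradient of a solution of $\dv(A\nabla u)=0$, with $A$ Lipschitz, is small everywhere once it is small on a subset of $\R^n$ of Hausdorff dimension greater than $n-2$. We prove this conjecture in the form of a Remez inequality. The inequality holds, more generally, for the content defined by any weighted Moran construction that avoids planes of codimension two. Such constructions can have arbitrarily small dimension.

We characterize the compact sets from which smallness propagates uniformly at all scales, give a covering estimate for critical sets that is polynomial in the doubling index, obtain a spectral inequality for Lipschitz metrics from all sets of codimension less than one, and show that the local Markov inequality of Jonsson and Wallin implies the global Markov inequality in every dimension.
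\end{abstract}

\maketitle

\section{Introduction}

A solution of a uniformly elliptic equation $\dv(A\nabla u)=0$ with Lipschitz coefficients cannot be very small on a ball unless it is small throughout its domain. Logunov and Malinnikova \cite{LM} showed that the ball can be replaced by any set $E\subseteq\R^n$ of Hausdorff dimension greater than $n-1$. Critical sets have codimension two, so one expects the inequality
\begin{equation}\label{eq:intro}
\sup_{B_1}|\nabla u|\leq C\Big(\sup_E|\nabla u|\Big)^{\gamma}\Big(\sup_{B_2}|\nabla u|\Big)^{1-\gamma}
\end{equation}
for the gradient to hold for smaller sets. They proved it when the dimension of $E$ exceeds $n-1-c_n$, for a small constant $c_n>0$, and conjectured that it holds whenever the dimension exceeds $n-2$. The function $x_1x_2$ shows that this threshold cannot be lowered. For harmonic functions the conjecture was proved by Malinnikova \cite{Ma} when $E$ lies in a hyperplane, and by Foster and Gallegos \cite{FG} for general $E$. The planar case was treated by Zhu \cite{Zh}. As far as we know, the bound $n-1-c_n$ has remained the best one for Lipschitz coefficients when $n\geq3$.

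In this paper we prove the conjecture (Corollary \ref{cor:LM}) and show that large dimension is only one way to obtain \eqref{eq:intro}. Our weighted Moran constructions are adapted from the work of Hare and Troscheit \cite{HT} on the lower Assouad dimension of measures. They considered Moran constructions in which every piece has two well separated children. A small ball must then miss a child in each generation, so it loses a fixed proportion of the weight each time, however much the pieces overlap. A similar loss of weight occurs in our argument, with the small ball replaced by the set of points at which the frequency of $u$ is nearly maximal. For this to work, that set has to be thin at every scale.

Section \ref{sec:def} collects what we need about the frequency. In Section \ref{sec:flat} we prove the main new estimate: points where the frequency stays within a fixed \emph{proportion} of a common value lie close to a plane of codimension two, uniformly in that value. For bounded frequency this is the cone splitting principle of Cheeger, Naber and Valtorta \cite{CNV}. With a hyperplane in place of the smaller plane, it is essentially Logunov's simplex lemma \cite{Lo}, from which we borrow the use of a barycentre. To gain the extra dimension we show that a counterexample would concentrate near a line, and we exclude this by a Carleman estimate. That estimate is classical; the appendix contains a short proof with the uniformity we require.

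In Section \ref{sec:moran} we prove a Remez inequality for weighted Moran constructions (Theorem \ref{thm:main}). As in \cite{Lo} and \cite{LM}, the proof lowers the frequency by a fixed factor at each stage. The construction by cubes gives the conjecture, together with a polynomial covering estimate for critical sets. Other constructions give \eqref{eq:intro} for sets of arbitrarily small dimension, including every self-similar set that does not lie in a plane of codimension two. They also lead to a geometric characterization of the compact sets for which \eqref{eq:intro} holds at all locations and scales. In the plane these are the sets of positive lower Assouad dimension.

Section \ref{sec:app} contains two applications, to sums of eigenfunctions and to Markov's inequality for polynomials of several variables.

\section{Definitions and basic properties of the frequency}\label{sec:def}

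\subsection{Solutions and their frequency}

Fix $n\geq2$ and $\Lambda\geq1$. Balls $B(x,r)$ are closed and $B_r=B(0,r)$. A \emph{$k$-plane} is an affine subspace of dimension $k$. The letters $c,C$ denote positive constants that may change from line to line.

By a \emph{solution} we mean a real, non-constant weak solution of $\dv(A\nabla u)=0$ in the interior of $B_2$ with bounded gradient, where $A$ is symmetric, $\Lambda^{-1}I\leq A\leq\Lambda I$, and $A$ has Lipschitz constant at most $\Lambda$. Solutions are locally in $C^{1,1/2}$ and $H^2$, with the usual interior estimates. For $x\in B_{3/2}$ put
\[
S_x=A(x)^{1/2},\qquad u_x(y)=u(x+S_xy)-u(x),\qquad A_x(y)=S_x^{-1}A(x+S_xy)S_x^{-1}.
\]
Then $\dv(A_x\nabla u_x)=0$ and $A_x(0)=I$. Set
\[
h(x,r)^2=r^{1-n}\int_{|y|=r}\frac{A_xy\cdot y}{|y|^2}\,u_x^2,\qquad
\beta(x,r)=\frac{r^{2-n}}{h(x,r)^2}\int_{|y|<r}A_x\nabla u_x\cdot\nabla u_x .
\]
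We use the monotonicity theorem of Garofalo and Lin \cite{GL}; see \cite{LMnotes} for this formulation.

\begin{theorem}\label{thm:GL}
There are $C_0>0$ and $r_1\in(0,1)$, depending only on $n$ and $\Lambda$, such that for every solution and every $x\in B_{3/2}$ the following hold on $0<r\leq r_1$: the function $h(x,r)$ is positive, $e^{C_0r}\beta(x,r)$ is non-decreasing, and $|r\partial_r\log h(x,r)-\beta(x,r)|\leq C_0r$.
\end{theorem}

\begin{definition}
The \textbf{frequency} and the \textbf{doubling index} of a solution $u$ are
\[
N(x,r)=e^{C_0r}\beta(x,r)\qquad\text{and}\qquad
\cD=\cD(u)=1+\log\frac{\sup_{B_2}|\nabla u|}{\sup_{B_1}|\nabla u|}.
\]
\end{definition}

Since $h(x,r)=O(r)$ as $r\to0$, we have $N(x,r)\geq1$. Therefore
\begin{equation}\label{eq:F}
|r\partial_r\log h(x,r)-N(x,r)|\leq CrN(x,r).
\end{equation}
We decrease $r_1$ so that $N/2\leq r\partial_r\log h\leq2N$. In particular $h$ increases with $r$, and the interior estimates give, for $0<t<1$,
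\begin{equation}\label{eq:sup}
c_t\sup_{|y|\leq tr}\big(|u_x|+r|\nabla u_x|\big)\leq h(x,r)\leq C\sup_{|y|\leq r}|u_x| .
\end{equation}

\subsection{Relationships with the gradient}

The next two facts are standard.

\begin{proposition}\label{prop:basic}
There are $c,C>0$ and $r_2\leq r_1/2$, depending only on $n$ and $\Lambda$, such that the following hold for every solution, every $x\in B_{3/2}$ and every $r\leq r_2$.

(i) $N(x,r)\leq C\cD$ and $h(x,r)\geq r^{C\cD}\sup_{B_2}|\nabla u|$.

(ii) If $N(x,r)\leq3/2$, then $|\nabla u(x)|\geq c\,h(x,r)/r$.
\end{proposition}

\begin{proof}
(i) Normalize so that $\sup_{B_2}|\nabla u|=1$. Then $h\leq C'$ for a constant $C'\geq1$. Put $\ell=1+\log(C'/h)$ and $R=r_1/2$. Integrating $r\partial_r\log h$ over $[R,2R]$ and over $[r,R]$ gives
\begin{equation}\label{eq:three}
N(x,R)\leq3\ell(x,R),\qquad \ell(x,r)\leq\big(1+6\log(R/r)\big)\ell(x,R).
\end{equation}
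Suppose $|x-x'|\leq R/(4\sqrt\Lambda)$. Then $x+S_xB_{R/(4\Lambda)}\subseteq x'+S_{x'}B_{R/2}$, so \eqref{eq:sup} gives $h(x,R/(4\Lambda))\leq Ch(x',R)$. Hence $\ell(x',R)\leq C\ell(x,R)$. If $x$ maximizes $|\nabla u|$ on $B_1$, then $\ell(x,R)\leq C\cD$ by \eqref{eq:sup}. A chain of boundedly many points extends this bound to all of $B_{3/2}$, and (i) follows from \eqref{eq:three}.

(ii) If no $c$ and $r_2$ work, there are solutions, points and radii $r\to0$ with $N(x,r)\leq3/2$ and $r|\nabla u(x)|/h(x,r)\to0$. A subsequence of the functions $u_x(ry)/h(x,r)$ converges in $C^1$, locally in the open unit ball, to a harmonic function $v$ with $v(0)=0$ and $\nabla v(0)=0$. Thus $h(x,rt)/h(x,r)$ has a limit which is $O(t^2)$ as $t\to0$. By \eqref{eq:F} this limit is at least $t^{3/2}$, a contradiction.
\end{proof}

\section{Flatness of the set of high frequency}\label{sec:flat}

\subsection{A maximum principle}

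Call a smooth function $\psi$ \emph{admissible} at a point if, at that point, $\nabla\psi\neq0$ and
\[
\psi''(\nu,\nu)+\psi''(\xi,\xi)<0\quad\text{for }\nu=\nabla\psi/|\nabla\psi|\text{ and every unit vector }\xi\perp\nu .
\]
This is H\"ormander's condition for the weight $-\psi$ and the Laplacian.

Let $v_j$ solve $\dv(A_j\nabla v_j)=0$ on balls that exhaust $\R^n$, where the symmetric matrices $A_j$ tend to $I$ in $W^{1,\infty}_{\rm loc}$. Given $T_j\to\infty$, define the \emph{upper limit}
\begin{equation}\label{eq:phi}
\varphi(y)=\lim_{\eta\to0}\ \limsup_{j\to\infty}\ \sup_{B(y,\eta)}T_j^{-1}\log|v_j| .
\end{equation}
This function is upper semicontinuous. For compact $K$ and continuous $\psi$, compactness gives
\begin{equation}\label{eq:relax}
\limsup_{j\to\infty}\max_K\big(T_j^{-1}\log|v_j|-\psi\big)\leq\max_K(\varphi-\psi).
\end{equation}

\begin{lemma}\label{lem:max}
If $\varphi(y_0)$ is finite and $\psi$ is admissible at $y_0$, then $\varphi-\psi$ does not have a local maximum at $y_0$.
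\end{lemma}

\begin{proof}
Suppose that it does. Adding a constant and $|y-y_0|^4$ to $\psi$, we may assume that the maximum is strict and equal to $0$. Choose $\eta>0$ so that $\varphi-\psi<0$ on $B(y_0,3\eta)\setminus\{y_0\}$ and Lemma \ref{lem:carleman} applies on this ball to $f=-\psi$. There is $\eps>0$ such that $\varphi-\psi\leq-3\eps$ when $\eta/2\leq|y-y_0|\leq3\eta$. By \eqref{eq:relax}, $|v_j|\leq e^{T_j(\psi-2\eps)}$ on this annulus for large $j$. The interior estimates, on balls where $\psi$ oscillates by less than $\eps$, then give
\[
|v_j|+|\nabla v_j|\leq Ce^{T_j(\psi-\eps)}\qquad\text{for }\eta\leq|y-y_0|\leq2\eta .
\]
Let $\chi$ be a smooth cut-off that equals $1$ on $B(y_0,\eta)$ and is supported in $B(y_0,2\eta)$. Since $\dv(A_j\nabla(\chi v_j))=2A_j\nabla\chi\cdot\nabla v_j+v_j\dv(A_j\nabla\chi)$, Lemma \ref{lem:carleman} with $T=T_j$ yields
\[
\int_{B(y_0,\eta)}e^{-2T_j\psi}v_j^2\leq Ce^{-2\eps T_j}.
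\]
Now apply the local boundedness estimate on a ball about $y_0$ where $\psi$ oscillates by less than $\eps/2$. It gives $\varphi(y_0)\leq\psi(y_0)-\eps/2$, a contradiction.
\end{proof}

\subsection{Planes of codimension two}

The point of the following theorem is that $\kappa$ does not depend on $T$.

\begin{theorem}\label{thm:flat}
For every $\tau\in(0,1)$ there is $\kappa\in(0,r_2]$, depending only on $n,\Lambda,\tau$, with the following property. Let $u$ be a solution, $r\leq\kappa^2$ and $T\geq3/2$. Suppose $Z\subseteq B_{3/2}$ has diameter at most $r$ and
\[
(1-\kappa)T\leq N(x,\kappa r)\leq N(x,r/\kappa)\leq T\qquad\text{for all }x\in Z .
\]
Then there is an $(n-2)$-plane $P$ with $\dist(x,P)\leq\tau r$ for all $x\in Z$.
\end{theorem}

\begin{proof}
Suppose there are counterexamples with $\kappa=\kappa_j\to0$ and $T=T_j$. We mostly omit the index $j$. Choose $x_0,\dots,x_{n-1}\in Z$ successively so that each $x_i$ with $i\geq1$ is at distance more than $\tau r$ from the affine span of its predecessors. Let $x_*$ be their barycentre. Normalize $u$ so that $h(x_0,r)=1$, and put
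\[
v_j(y)=u(x_*+rS_{x_*}y)-u(x_*).
\]
These functions vanish at $0$ and solve equations whose coefficients tend to $I$ in $W^{1,\infty}_{\rm loc}$. After passing to a subsequence, the points $r^{-1}S_{x_*}^{-1}(x_i-x_*)$ converge to affinely independent points $p_0,\dots,p_{n-1}$. They have barycentre $p_*=0$ and lie in $B_D$, where $D=\sqrt\Lambda$.

Write $o_j(p,t)$ for the oscillation of $v_j$ on $B(p,t)$. Since $S_{x_*}^{-1}S_{x_i}\to I$, \eqref{eq:sup} shows that for fixed $0<t'<t<t''$, for $i\in\{0,\dots,n-1,*\}$ and for large $j$,
\begin{equation}\label{eq:osc}
c\,o_j(p_i,t')\leq h(x_i,rt)\leq C\,o_j(p_i,t''),
\end{equation}
with $c,C$ independent of $j$. The hypothesis and \eqref{eq:F} give, for fixed $t>0$,
\begin{equation}\label{eq:pinch}
\log h(x_i,rt)=\log h(x_i,r)+T_j(\log t+o(1)),\qquad 0\leq i\leq n-1 .
\end{equation}
Passing to a further subsequence, we have one of two cases.

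\smallskip
Case 1: $T_j\to T<\infty$. By \eqref{eq:osc} and \eqref{eq:pinch} the $v_j$ are locally bounded, so a subsequence converges in $C^1_{\rm loc}$ to an entire harmonic function $v$. It is not constant, because $h(x_0,r)=1$. By \eqref{eq:pinch}, the mean square of $v-v(p_i)$ over the sphere of radius $t$ about $p_i$ is a constant multiple of $t^{2T}$. Expanding in spherical harmonics, we see that $T$ is an integer, so $T\geq2$, and that $v-v(p_i)$ is homogeneous of degree $T$ about $p_i$. Subtracting Euler's identities at $p_i$ and $p_0$ shows that $(p_i-p_0)\cdot\nabla v$ is constant. This constant is zero, since $\nabla v(p_0)=0$. Thus $v$ is a harmonic function of one variable. It is therefore affine, which contradicts $T\geq2$.

\smallskip
Case 2: $T_j\to\infty$. Let $\varphi$ be the upper limit \eqref{eq:phi}. We first prove that
\begin{equation}\label{eq:upper}
\varphi(y)\leq\log\max\{|y-p_i|,D\}\qquad\text{for }y\in\R^n,\ 0\leq i\leq n-1,
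\end{equation}
and
\begin{equation}\label{eq:lower}
\max_{B_t}\varphi\geq\log t\qquad\text{for }t>1 .
\end{equation}
By \eqref{eq:osc} and \eqref{eq:pinch}, $T_j^{-1}\log o_j(p_0,t)\to\log t$ for every $t>0$. Compare balls about $p_i$ with balls about $p_0$ and use \eqref{eq:osc} again. This gives, for $t>2D$ and $i\in\{0,\dots,n-1,*\}$,
\begin{equation}\label{eq:far}
\log(t-2D)-o(1)\leq T_j^{-1}\log h(x_i,rt)\leq\log(t+2D)+o(1).
\end{equation}
For $i\neq*$, combine this with \eqref{eq:pinch} and let $t\to\infty$ to obtain $\limsup_jT_j^{-1}\log h(x_i,r)\leq0$. Hence $\limsup_jT_j^{-1}\log o_j(p_i,t)\leq\log t$ for all $t>0$. As $v_j(0)=0$ and $|p_i|\leq D$, this proves \eqref{eq:upper}.

For \eqref{eq:lower}, put $\ell_j(t)=T_j^{-1}\log h(x_*,rt)$ and fix a large $R>t$. By \eqref{eq:F}, the monotonicity of $N(x_*,\cdot)$ and \eqref{eq:far},
\[
\limsup_j\frac{\ell_j(R)-\ell_j(t)}{\log(R/t)}\leq\limsup_j\frac{\ell_j(R^2)-\ell_j(R)}{\log R}\leq1+O\Big(\frac1{R\log R}\Big).
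\]
Together with \eqref{eq:far}, this gives $\liminf_j\ell_j(t)\geq\log t-O(1/R)$. Let $R\to\infty$. By \eqref{eq:osc} and \eqref{eq:relax} we get $\max_{B_{t''}}\varphi\geq\log t$ whenever $1<t<t''$, and \eqref{eq:lower} follows.

Next we show that $\varphi$ concentrates near a line. Write $y=(y',y_n)$ and rotate so that the $p_i$ lie in $\{y_n=0\}$. The origin is interior to their convex hull in this hyperplane, so there is $a>0$ such that $\max_iy\cdot p_i\geq a|y'|$ for all $y$. Hence $\min_i|y-p_i|^2\leq|y|^2-2a|y'|+D^2$. Put $\varphi_t(y)=\varphi(ty)-\log t$, which is the upper limit associated with the solutions $t^{-T_j}v_j(ty)$. By \eqref{eq:upper},
\begin{equation}\label{eq:conc}
\varphi_t(y)\leq\log|y|-\frac{a|y'|}{t|y|^2}+\frac{D^2}{2t^2|y|^2}\qquad\text{for }|y|\geq2D/t .
\end{equation}
By \eqref{eq:lower} there is $z_t\in B_1$ with $\varphi_t(z_t)\geq0$. Then \eqref{eq:upper} forces $|z_t|\geq1-D/t$, and \eqref{eq:conc} forces $a|z_t'|\leq D^2/(2t)$ for large $t$. After a reflection, if necessary, $z_t$ tends to $e_n=(0,\dots,0,1)$ along a sequence $t\to\infty$. We restrict $t$ to this sequence.

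Finally, on $U=B(e_n,1/2)$ consider\footnote{The function $\log|y|$ just fails to be admissible. It is a limiting Carleman weight in the sense of \cite{KSU}.}
\[
\psi=\log|y|+\eps g,\qquad g(y)=(y_n-1)^2-2|y'|^2,\qquad\eps=\frac a{4t}.
\]
Let $\nu_0=y/|y|$ and $\nu=\nabla\psi/|\nabla\psi|=\nu_0+O(\eps)$, and let $\xi\perp\nu$ be a unit vector. Then
\[
\psi''(\nu,\nu)+\psi''(\xi,\xi)=\frac{2-2(\nu\cdot\nu_0)^2-2(\xi\cdot\nu_0)^2}{|y|^2}+\eps\big(6(\nu_n^2+\xi_n^2)-8\big)\leq O(\eps^2)-2\eps .
\]
So $\psi$ is admissible throughout $U$ when $t$ is large. On $U$ we have $4|y'|/|y|^2\geq3|y'|^2$, and \eqref{eq:conc} becomes
\[
\varphi_t(y)-\psi(y)\leq-\eps|y-e_n|^2+2D^2/t^2 .
\]
Thus $\varphi_t-\psi\leq-\eps/4+O(\eps^2)$ on $\partial U$. On the other hand, $(\varphi_t-\psi)(z_t)\geq-\eps g(z_t)$ and $g(z_t)\to0$. For large $t$, the maximum of $\varphi_t-\psi$ on $U$ is therefore finite and is attained in the interior. This contradicts Lemma \ref{lem:max}.
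\end{proof}

\section{Propagation of smallness from Moran sets}\label{sec:moran}

\subsection{Weighted Moran constructions}

We modify the construction of \cite[\S3]{HT} in two ways. The weights need not be additive, and the children are asked to escape from planes instead of points. Let $\Sigma$ be a finite alphabet. For a finite word $v$, write $|v|$ for its length and $[v]\subseteq\Sigma^{\mathbb N}$ for its cylinder. The empty word is $\varnothing$.

\begin{definition}\label{def:moran}
A \textbf{weighted Moran construction avoiding $k$-planes} assigns to each finite word $v$ a non-empty compact set $M_v\subseteq\R^n$, a size $r_v>0$ and a weight $m_v>0$, with $m_\varnothing=1$. We require constants $\rho,\tau,\lambda\in(0,1)$ and $L\geq1$ such that for all $v$:
\begin{enumerate}[(a)]
\item $\diam M_v\leq r_v$, and $M_{vi}\subseteq M_v$ for all $i\in\Sigma$;
\item $\rho r_v\leq r_{vi}\leq r_v/2$ for all $i\in\Sigma$;
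\item $\sum_{i\in\Sigma}m_{vi}\leq Lm_v$;
\item for every $k$-plane $P$, the children with $\dist(M_{vi},P)\leq\tau r_v$ have total weight at most $\lambda m_v$.
\end{enumerate}
\end{definition}

No disjointness is assumed. Let $\pi(\omega)$ be the unique point common to the sets $M_v$ with $\omega\in[v]$. For $\Omega\subseteq\Sigma^{\mathbb N}$ and $E\subseteq\R^n$, define the \emph{content} by
\[
\cC(\Omega)=\inf\Big\{\sum_{v\in S}m_v:\ \Omega\subseteq\bigcup_{v\in S}[v]\Big\},\qquad\cC(E)=\cC(\pi^{-1}E),
\]
where $S$ ranges over sets of finite words. The content is countably subadditive and $\cC([v])\leq m_v$.

\begin{theorem}\label{thm:main}
Consider a weighted Moran construction avoiding $(n-2)$-planes, with $M_\varnothing\subseteq B_{3/2}$. There is $C$, depending only on $n,\Lambda,\rho,\tau,\lambda,L$ and $r_\varnothing$, such that for every solution $u$ and every $E\subseteq B_{3/2}$ with $\theta=\cC(E)>0$,
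\begin{equation}\label{eq:remez}
\sup_{B_1}|\nabla u|\leq(2/\theta)^{C\cD(u)}\sup_E|\nabla u| .
\end{equation}
In particular, \eqref{eq:intro} holds with constant $e$ and exponent $\gamma=(1+C\log(2/\theta))^{-1}$.
\end{theorem}

Take $\kappa$ from Theorem \ref{thm:flat}, and let $p,q$ be the least non-negative integers with $2^{-p}\leq\kappa$ and $2^{-q}r_\varnothing\leq\kappa^2$. For $|v|\geq q$ put
\[
\cN_v=\sup_{x\in M_v}N(x,r_v).
\]
Then $1\leq\cN_{vi}\leq\cN_v\leq C\cD$. Given $v$, we call a descendant $w$ of $v$ (possibly $v$ itself) \emph{high} if $\cN_w>(1-\kappa)\cN_v$. We call $w$ a \emph{stopping word} of $v$ if it is not high but its parent is. The \emph{depth} of $w$ is $|w|-|v|$.

\begin{lemma}\label{lem:loss}
Suppose $|v|\geq q$ and $\cN_v\geq3/2$. The high words of depth $j$ have total weight at most $C_1\lambda^jm_v$, and the stopping words have total weight at most $C_2m_v$. Here $C_1=(L/\lambda)^{2p}$ and $C_2=LC_1/(1-\lambda)$.
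\end{lemma}

\begin{proof}
Put $T=\cN_v$. For a descendant $w$ of $v$, let
\[
Z_w=\{x\in M_w:N(x,\kappa r_w)>(1-\kappa)T\},
\]
and call $w$ \emph{live} if $Z_w\neq\emptyset$. By monotonicity $Z_{wi}\subseteq Z_w$, so only live words have live children.

If $w$ has depth at least $p$, then $r_w/\kappa\leq r_v$, so $N(x,r_w/\kappa)\leq T$ on $M_w$. By Theorem \ref{thm:flat}, $Z_w$ lies within $\tau r_w$ of an $(n-2)$-plane. For every live child $wi$ the set $M_{wi}$ meets $Z_w$, so by (d) these children have total weight at most $\lambda m_w$. Using (c) for the first $p$ generations, we conclude that the live words of depth $j$ have total weight at most $(L/\lambda)^p\lambda^jm_v$.

If $w$ is high and has depth $j\geq p$, then its ancestor of depth $j-p$ is live. With (c), this proves the first claim for $j\geq p$. For $j<p$ it follows from (c) alone. Every stopping word is a child of a high word, so summing over $j$ gives the second claim.
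\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega=\pi^{-1}E$ and $\theta_v=\cC(\Omega\cap[v])/m_v\leq1$. The words of length $q$ have total weight at most $L^q$, so one of them, $v_0$, satisfies $\theta_{v_0}\geq L^{-q}\theta$.

Suppose $v=v_i$ has been chosen, with $\theta_v>0$ and $\cN_v\geq3/2$. Let $J$ be the least integer with $C_1\lambda^J\leq\theta_v/2$. The cylinder $[v]$ is covered by the cylinders of the high words of depth $J$ and of the stopping words of depth at most $J$. By subadditivity and Lemma \ref{lem:loss}, the latter words satisfy $\sum_w\theta_wm_w\geq\theta_vm_v/2$. Their total weight is at most $C_2m_v$, so one of them has $\theta_w\geq\theta_v/(2C_2)$. We take it as $v_{i+1}$. By induction,
\[
\cN_{v_i}\leq C(1-\kappa)^i\cD,\qquad\theta_{v_i}\geq(2C_2)^{-i}L^{-q}\theta,\qquad|v_{i+1}|-|v_i|\leq C\big(i+\log(2/\theta)\big).
\]
The process therefore ends at a word $v_k$ with $\cN_{v_k}<3/2$. As $\theta_{v_k}>0$, there is a point $x\in E\cap M_{v_k}$.

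We now telescope along the chosen words. Since $x\in M_{v_i}$ for every $i$,
\[
\log\frac{h(x,r_{v_0})}{h(x,r_{v_k})}\leq2\sum_{i<k}\cN_{v_i}\log\frac{r_{v_i}}{r_{v_{i+1}}}
\leq C\cD\sum_{i\geq0}(1-\kappa)^i\big(i+\log(2/\theta)\big)\leq C\cD\log(2/\theta).
\]
As $r_{v_0}\geq\rho^qr_\varnothing$, Proposition \ref{prop:basic}(i) gives $h(x,r_{v_0})\geq e^{-C\cD}\sup_{B_1}|\nabla u|$. Proposition \ref{prop:basic}(ii) gives $|\nabla u(x)|\geq c\,h(x,r_{v_k})$. Together these prove \eqref{eq:remez}. For the last assertion, take logarithms in \eqref{eq:remez}, substitute the definition of $\cD$ and collect the terms in $\log\sup_{B_1}|\nabla u|$.
\end{proof}

\subsection{Hausdorff content and critical sets}

Let $\cH^s_\infty(E)$ be the infimum of $\sum_i(\diam U_i)^s$ over countable covers $\{U_i\}$ of $E$. This is positive for every $s$ below the Hausdorff dimension of $E$. The next result is the conjecture of Logunov and Malinnikova.

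\begin{corollary}\label{cor:LM}
Let $0<\delta\leq2$. There is $C=C(n,\Lambda,\delta)$ such that for every solution $u$ and every $E\subseteq B_1$ with $\theta=\cH^{n-2+\delta}_\infty(E)>0$,
\[
\sup_{B_1}|\nabla u|\leq(C/\theta)^{C\cD(u)}\sup_E|\nabla u| .
\]
Consequently \eqref{eq:intro} holds with constants depending only on $n,\Lambda,\delta$ and $\theta$.
\end{corollary}

\begin{proof}
Put $s=n-2+\delta$. Cover $B_1$ by boundedly many cubes of diameter $1/2$ contained in $B_{3/2}$. One of them, $Q$, has $\cH^s_\infty(E\cap Q)\geq c\theta$. Let the $M_v$ be the closed $K$-adic subcubes of $Q$, with $r_v=\diam M_v$, $m_v=K^{-s|v|}$ and $\tau=1/K$. At most $C_nK^{n-2}$ children of a cube $M_v$ come within $\tau r_v$ of a given $(n-2)$-plane. So (d) holds with $\lambda=C_nK^{-\delta}$, which is less than $1$ for large $K$. Conditions (a)--(c) are clear, and $\cC(E)\geq\cH^s_\infty(E\cap Q)$. Now apply Theorem \ref{thm:main}.
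\end{proof}

\begin{corollary}\label{cor:crit}
Let $0<\delta\leq2$. There is $C=C(n,\Lambda,\delta)$ such that for every solution $u$ and $0<r\leq1$, the $r$-neighbourhood of $\{x\in B_1:\nabla u(x)=0\}$ has volume at most $C\cD(u)^Cr^{2-\delta}$.
\end{corollary}

\begin{proof}
Use the construction above in each of the cubes $Q$. Let $G_0$ be the set of words of length $q$. Let $G_{i+1}$ consist of the stopping words of those $v\in G_i$ with $\cN_v\geq3/2$. By Lemma \ref{lem:loss}, $G_i$ has total weight at most $L^qC_2^i$. It is empty for $i>C\log(2\cD)$, because $1\leq\cN_v\leq C(1-\kappa)^i\cD$ on $G_i$. So $G=\bigcup_iG_i$ has total weight at most $C\cD^C$.

Suppose $|w|=j\geq q$ and $M_w$ contains a critical point. Then $\cN_w>3/2$ by Proposition \ref{prop:basic}(ii). If $v$ is the longest prefix of $w$ in $G$, then $\cN_v\geq3/2$ and $w$ is high for $v$. By Lemma \ref{lem:loss}, all such $w$ have total weight at most $C\cD^C$. Hence there are at most $C\cD^CK^{sj}$ of them. Choosing $K^{-j}$ comparable to $r$ finishes the proof.
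\end{proof}

\begin{remark}
The exponent $2-\delta$ appears in \cite{CNV} with an inexplicit dependence on the frequency. Naber and Valtorta \cite{NV} obtained the exponent $2$, with a constant of the form $C^{\cD^2}$. Our argument does not give a polynomial constant when $\delta=0$.
\end{remark}

\subsection{Sets of small dimension}

\begin{example}
Let $F\subseteq B_1$ be the attractor of contracting similarities $f_i$, and let $\mu$ be the self-similar measure with positive probabilities $a_i$. Assume only that $F$ lies in no $(n-2)$-plane. By compactness there is $\tau<1/2$ such that every $(n-2)$-plane is at distance more than $2\tau\diam F$ from some point of $F$. Passing to an iterate, we may assume that all contraction ratios are at most $\tau$. Then the sets $M_v=f_v(F)$, with $r_v=\diam M_v$ and product weights, satisfy Definition \ref{def:moran} with $\lambda=1-\min_ia_i$. Moreover $\cC\geq\mu$. Applying \eqref{eq:remez} to a sublevel set gives
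\[
\mu\Big\{x:|\nabla u(x)|\leq\eps\sup_{B_1}|\nabla u|\Big\}\leq2\eps^{c/\cD(u)}.
\]
The pieces may overlap in any way, and the dimension of $F$ may be as small as we like.
\end{example}

Following \cite{BFKRW}, we call a non-empty compact set $F$ \emph{$k$-diffuse} if there are $\tau_0,r_0\in(0,1)$ with this property: for every $x\in F$, every $r\leq r_0$ and every $k$-plane $P$, some $y\in F\cap B(x,r)$ has $\dist(y,P)>\tau_0r$. The $0$-diffuse sets are the uniformly perfect ones, that is, those of positive lower Assouad dimension \cite{KLV}.

\begin{theorem}\label{thm:char}
For a non-empty compact set $F\subseteq\R^n$ the following are equivalent.

(i) $F$ is $(n-2)$-diffuse.

(ii) For every $\Lambda$ there are $C,\gamma,r_0>0$ such that
\[
\sup_{B(x,r)}|\nabla u|\leq C\Big(\sup_{F\cap B(x,r)}|\nabla u|\Big)^\gamma\Big(\sup_{B(x,2r)}|\nabla u|\Big)^{1-\gamma}
\]
whenever $x\in F$, $r\leq r_0$ and $\dv(A\nabla u)=0$ in $B(x,2r)$, with $A$ as in Section \ref{sec:def}.

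(iii) The inequality in (ii) holds, with uniform constants, for harmonic polynomials of degree two.
\end{theorem}

\begin{proof}
Assume (i), and rescale $B(x,r)$ to $B_1$. This does not increase the Lipschitz constant of $A$. Put $x_\varnothing=0$, $r_v=2(\tau_0/16)^{|v|}$ and $M_v=B(x_v,r_v/2)$. Here the centres $x_{vi}$ run through a maximal $(\tau_0r_v/32)$-separated subset of $F\cap B(x_v,r_v/4)$. We repeat centres, if necessary, so that their number depends only on $n$ and $\tau_0$, and we divide the weight equally among the children.

Given an $(n-2)$-plane, some point of $F\cap B(x_v,r_v/4)$ is at distance more than $\tau_0r_v/4$ from it. So some child is at distance more than $\tau_0r_v/8$ from it, and Definition \ref{def:moran} is satisfied. The image of $\pi$ lies in $F\cap B_1$, so this set has content $1$. Theorem \ref{thm:main} now gives (ii).

Clearly (ii) implies (iii). Assume (iii), and suppose $F\cap B(x,r)$ lies within $\eta r$ of an $(n-2)$-plane $P$, where $\eta\leq1$. Choose orthonormal coordinates with $P=\{y_1=y_2=0\}$ and take $u=y_1y_2$. Then $|\nabla u|=\dist(\cdot,P)$, and (iii) gives $1\leq3C\eta^\gamma$. So $\eta$ is bounded below, which is (i).
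\end{proof}

\begin{remark}
Theorem \ref{thm:main} also has a version for $u$ itself. If $u$ solves an equation in $\R^n$, then $t\,u(x)$ solves the equation with matrix $A\oplus1$ in $\R^{n+1}$, and its gradient at $(x,0)$ is $(0,u(x))$. A construction avoiding hyperplanes in $\R^n$ avoids $(n-1)$-planes in $\R^{n+1}$. So the smallness of $u$ propagates from every set of positive content for such a construction.
\end{remark}

\section{Eigenfunctions and polynomials}\label{sec:app}

Both applications use the following observation. If $F\subseteq\R^d$ is $(d-1)$-diffuse, then so is $F\times\{0\}\subseteq\R^{d+1}$. Indeed, a $(d-1)$-plane of $\R^{d+1}$ projects into a hyperplane of $\R^d$.

\subsection{Sums of eigenfunctions}

Let $X$ be a compact connected smooth $d$-manifold without boundary, with a Lipschitz Riemannian metric $g$. Let $\phi_k$ be real orthonormal Laplace eigenfunctions with eigenvalues $\sigma_k^2$, where $\sigma_k\geq0$. Burq and Moyano \cite{BM} proved a spectral inequality from sets of sufficiently small codimension and used it to control the heat equation. In the analytic setting, codimension less than one suffices \cite{GLMO}. Nodal sets show that this is the best possible condition on the dimension. We obtain it for Lipschitz metrics, using the harmonic extension of \cite{JL} as in \cite{BM}.

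\begin{corollary}
Suppose $E\subseteq X$ has Hausdorff dimension greater than $d-1$, or contains a set that is $(d-1)$-diffuse in some chart. Then there is $C$ such that, for all $\sigma\geq0$ and all real $f=\sum_{\sigma_k\leq\sigma}a_k\phi_k$,
\[
\sup_X|f|\leq Ce^{C\sigma}\sup_E|f| .
\]
\end{corollary}

\begin{proof}
Put $U(x,t)=\sum a_k\sigma_k^{-1}\sinh(\sigma_kt)\phi_k(x)$, where the factor in $t$ is read as $t$ when $\sigma_k=0$. In a chart, $U$ solves the equation with Lipschitz matrix $\sqrt{\det g}\,(g^{-1}\oplus1)$, and $\nabla U(x,0)=(0,f(x))$. The interior estimates bound $|\nabla U|$ on $X\times[-1,1]$ by $M=Ce^{2\sigma}\sup_X|f|$.

Apply Corollary \ref{cor:LM} or Theorem \ref{thm:char} to $E\times\{0\}$ in one chart. This bounds $|\nabla U|$ by $C(\sup_E|f|)^\gamma M^{1-\gamma}$ on a fixed ball centred on $X\times\{0\}$. Next apply Corollary \ref{cor:LM} along finitely many chains of overlapping balls. This gives the same bound, with a smaller $\gamma$, on all of $X\times\{0\}$. Rearranging completes the proof.
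\end{proof}

\subsection{Markov's inequality}

Jonsson and Wallin \cite{JW} studied the sets $F\subseteq\R^d$ on which Markov's inequality holds locally, with constants that may depend on the degree in any way. They showed that these are the $(d-1)$-diffuse sets. For subsets of the complex plane, Lithner \cite{Li} proved that the local inequality implies the global one, in which the constant grows polynomially with the degree. We know of no earlier proof in several variables.

\begin{corollary}
Let $F\subseteq\R^d$ be compact and $(d-1)$-diffuse. There are $C,\alpha,r_0>0$ such that every complex polynomial $Q$ of degree at most $k$, where $k\geq1$, satisfies
\[
|Q(z)|\leq\exp\big(Ck\dist(z,F)^\alpha\big)\sup_F|Q|\qquad\text{for }z\in\mathbb C^d\text{ with }\dist(z,F)\leq r_0 .
\]
In particular, $F$ is not pluripolar and $\sup_F|\nabla Q|\leq Ck^{1/\alpha}\sup_F|Q|$.
\end{corollary}

\begin{proof}
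Fix $x\in F$ and $r\leq r_0$, and put $F'=F\cap B(x,r)$. For real $Q$, the polynomial
\[
U(y,t)=\sum_{j\geq0}\frac{(-1)^jt^{2j+1}}{(2j+1)!}\Delta^jQ(y)
\]
is harmonic, and $\nabla U(y,0)=(0,Q(y))$. As $\nabla U$ has degree at most $k$, its supremum over a ball grows by at most a factor $C^k$ when the ball is doubled. Theorem \ref{thm:char} therefore gives $\sup_{B(x,r)}|Q|\leq C^k\sup_{F'}|Q|$.

Separating real and imaginary parts, and passing from the real ball to the complex ball $\mathbb B(x,r)$ by the Bernstein--Walsh inequality, we obtain
\begin{equation}\label{eq:BW}
\sup_{\mathbb B(x,r)}|Q|\leq e^{C_3k}\sup_{F'}|Q|
\end{equation}
for all complex $Q$, with $C_3>0$ independent of $x,r,k$. By the Siciak--Zakharyuta theorem \cite[Theorem 5.1.7]{Kl}, this has the following consequence. Every plurisubharmonic function on $\mathbb C^d$ that is at most $\log^+|z|+O(1)$, and is non-positive on $F'$, is at most $C_3$ on $\mathbb B(x,r)$.

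Now take $Q\neq0$. Put $w=k^{-1}\log(|Q|/\sup_F|Q|)$, $\omega(r)=\max\{0,\sup_{\mathbb B(x,r)}w\}$ and $R=e^{2C_3}$. If $\omega(Rr)>0$, consider the function equal to
\[
\max\Big\{\frac{\log R}{\omega(Rr)}\,w(z),\ \log\frac{|z-x|}r\Big\}
\]
on $\mathbb B(x,Rr)$ and to $\log(|z-x|/r)$ elsewhere. It is plurisubharmonic and non-positive on $F'$, so it is at most $C_3$ on $\mathbb B(x,r)$. Hence $\omega(r)\leq\omega(Rr)/2$, and this is trivially true if $\omega(Rr)=0$. Since $\omega(r_0)\leq C_3$ by \eqref{eq:BW}, iteration gives $\omega(r)\leq Cr^\alpha$ with $\alpha=\log2/\log R$. This is the first assertion. It bounds the extremal function of $F$ near $F$, so $F$ is not pluripolar. The gradient bound follows from Cauchy's estimate on balls of radius $r_0k^{-1/\alpha}$.
\end{proof}

\appendix

\section{A Carleman Estimate}

The following is a case of H\"ormander's estimate \cite[Chapter 28]{Ho}. We include the proof to make the uniformity in $A$ explicit.

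\begin{lemma}\label{lem:carleman}
Let $f$ be smooth, with $-f$ admissible at $y_0$. There are a ball $B$ centred at $y_0$ and constants $\eta,T_0,C>0$ with the following property. If $A$ is symmetric and Lipschitz with $|A-I|+|\nabla A|\leq\eta$ on $B$, if $T\geq T_0$, and if $v\in H^2$ is supported in the interior of $B$, then
\[
T^3\int e^{2Tf}v^2\leq C\int e^{2Tf}\big(\dv(A\nabla v)\big)^2 .
\]
\end{lemma}

\begin{proof}
By hypothesis there is a number $\sigma$ such that $f''(\nu,\nu)>\sigma>-f''(\xi,\xi)$ at $y_0$, for $\nu=\nabla f/|\nabla f|$ and all unit vectors $\xi\perp\nu$. By compactness and continuity there are $K,c>0$ and a ball $B$ on which
\begin{equation}\label{eq:pos}
f''(\zeta,\zeta)+\sigma|\zeta|^2+K(\nabla f\cdot\zeta)^2\geq c|\zeta|^2\quad(\zeta\in\R^n),\qquad f''(\nabla f,\nabla f)-\sigma|\nabla f|^2\geq c .
\end{equation}
By density we may take $v$ smooth. Put $w=e^{Tf}v$, $b=A\nabla f$, $q=b\cdot\nabla f$, $m=\Delta f+2\sigma$ and $\cE=\int(|\nabla w|^2+T^2w^2)$. Then
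\[
e^{Tf}\dv(A\nabla v)=Sw-TRw+T(m-\dv b)w,
\]
where $Sw=\dv(A\nabla w)+T^2qw$ and $Rw=2b\cdot\nabla w+mw$. Integration by parts, which differentiates $A$ only once, gives
\begin{align*}
-\int Sw\,Rw={}&\int\Big(2\sum_{i,k}(A\nabla w)_i\,\partial_ib_k\,\partial_kw+(m-\dv b)A\nabla w\cdot\nabla w-\sum_kb_k(\partial_kA)\nabla w\cdot\nabla w\Big)\\
&+\int wA\nabla w\cdot\nabla m+T^2\int\big(\dv(qb)-qm\big)w^2\\
={}&2\int\big(f''(\nabla w,\nabla w)+\sigma|\nabla w|^2\big)+2T^2\int\big(f''(\nabla f,\nabla f)-\sigma|\nabla f|^2\big)w^2\\
&+O(\eta+T^{-1})\cE .
\end{align*}
Also $\int(Rw)^2\geq2\int(\nabla f\cdot\nabla w)^2-O(\eta^2+T^{-2})\cE$. For $T\geq2K$, \eqref{eq:pos} now yields
\[
\int(Sw-TRw)^2\geq-2T\int Sw\,Rw+2KT\int(Rw)^2\geq\big(4c-O(\eta+T^{-1})\big)T\cE .
\]
The remaining term satisfies $\int T^2(m-\dv b)^2w^2\leq C\cE$. Taking $\eta$ small and $T_0$ large proves the lemma.
\end{proof}

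\end{document}
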